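# Murphy's law for Gorenstein surface singularities, curve singularities and fat points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every singularity type of finite type over ℤ occurs as the versal deformation space of a normal Gorenstein surface singularity. This answers a question of Vakil. The same holds for reduced Gorenstein curve singularities and for Gorenstein fat points. Hence the Hilbert scheme of points satisfies Murphy's law, even on its Gorenstein locus. We also prove Vakil's conjecture that canonically embedded surfaces with property $N_p$ satisfy Murphy's law. The equations in the proof resemble Stevens's rolling factors equations for cones over hyperelliptic curves.

## 1. Introduction

A *singularity type* is a class of pointed schemes of finite type over ℤ, under the equivalence relation generated by smooth morphisms. A moduli problem *satisfies Murphy's law* if every singularity type occurs on it [V]. For a versal deformation space, this is understood on complete local rings, up to adjoining formal variables.

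### Previous results

Vakil [V, Theorem 1.1] proved Murphy's law for the Hilbert scheme of smooth surfaces in $\mathbb P^5$, for surfaces with very ample canonical bundle, and for isolated normal Cohen–Macaulay *threefold* singularities. He left the following problems open [V, §2, "Further questions"].

* "Do deformations of surface singularities (say isolated and Cohen-Macaulay) satisfy Murphy's Law?"
* Catanese asked whether Murphy's law holds for canonically embedded surfaces cut out by quadrics. Vakil conjectured that, for every $p$, it holds for canonically embedded surfaces with property $N_p$.

For normal surface singularities, many particular pathologies are known, for example from [P], [St] and [dJvS]. I know of no earlier proof of Murphy's law for isolated singularities of dimension below three.

In dimension zero, Erman [E] proved Murphy's law for the torus-fixed locus of the Hilbert scheme of points. Jelisiejew [J] proved it *up to retraction* for the Hilbert scheme of points of $\mathbb A^{16}$. There the prescribed singularity appears as a retract of the local structure, which is not itself determined. Oszer [O] recently showed that the Gorenstein locus is nonreduced, by exhibiting embedded points.

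### New results

**Theorem 1.** *Each of the following satisfies Murphy's law.*

1. *Versal deformations of normal Gorenstein surface singularities. Cones over smooth half-canonical curves suffice.*
2. *Versal deformations of reduced Gorenstein curve singularities. Cones over finite sets of points suffice.*
3. *The Gorenstein locus of $\coprod_{m,s}\operatorname{Hilb}^s(\mathbb A^m_{\mathbb Z})$. Graded algebras of socle degree four suffice.*
4. *For any fixed $p\ge1$, versal deformations of smooth surfaces whose canonical bundle is very ample and satisfies $N_p$.*

For example, the Gorenstein locus has generically nonreduced components. For every prime $\ell$, there are normal Gorenstein surface singularities, reduced Gorenstein curve singularities and Gorenstein fat points in characteristic $\ell$ that do not lift to characteristic zero.

The embedding dimension in (3) depends on the singularity type. We do not remove the retraction from Jelisiejew's theorem for a fixed ambient space.

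Theorem 1 follows from a transfer theorem. Fix an infinite field $k$ and a complete Noetherian local ring $\Lambda$ with residue field $k$. Deformations are taken over Artin local $\Lambda$-algebras with residue field $k$. For functors with hulls, write $F\sim G$ if the hulls become isomorphic after adjoining finitely many formal variables to each.

**Theorem 2.** *Let $Y\subset\mathbb P^r_k$ be smooth and closed, of pure codimension at least two, with local Hilbert functor $\operatorname{Hilb}_Y$. Let $d\in\{0,1,2,3\}$ and $p\ge1$. There is a standard graded Gorenstein $k$-algebra $A$ of dimension $d$, with $\omega_A\cong A(4-d)$, with property $N_p$, and with $\operatorname{Proj}A$ smooth, such that:*

* *if $d\le2$, then $\operatorname{Def}_A\sim\operatorname{Hilb}_Y$;*
* *if $d=3$, then $A$ is the canonical ring of $S=\operatorname{Proj}A$, and $\operatorname{Def}_S\sim\operatorname{Hilb}_Y$.*

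Here $\operatorname{Def}_A$ is the functor of *all* deformations of $A$, graded or not. Its hull is the versal base of the singularity at the vertex.

### Method

Stevens [St, §2] views a hyperelliptic curve as given by essentially one equation on a scroll. The equations of the curve in projective space arise by multiplying this one by monomials. This is the *rolling factors* format, a term due to Reid. He shows that infinitesimal deformations of negative weight come from the scroll, and then computes with the rolling relations.

Our equations have a similar format on a Veronese variety. If $B=P/J$ with $P$ a polynomial ring, each equation $f\in J$ of degree less than $e$ rolls into the equations $f\cdot P_{e-\deg f}$ of $A=B^{(e)}$ inside $P^{(e)}$. We show that deformations of $A$ of weight at most zero stay inside the Veronese cone and keep this format. Negative weights then disappear, and weight zero recovers the graded deformations of $B$.

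Eliminating negative weights, as in [J], gives only a retraction. The normalization $\omega_A\cong A(4-d)$ removes it. The number four is large enough for the rolling argument and small enough that obstructions of positive weight vanish.

## 2. Conventions

We write $T_i(W,M)$ and $T^i(W,M)$ for the André–Quillen homology and cohomology of a $k$-algebra $W$ [An, LS]. We put $T^i(W)=T^i(W,W)$, and $\mathbb L$ denotes the cotangent complex.

For a graded quotient $B=P/J$ of a standard graded polynomial ring, $t_i(B)$ is the top degree of $\operatorname{Tor}_i^P(B,k)$. Property $N_p$ means that $t_i(B)\le i+1$ for $i\le p$. We put $M^{(e)}=\bigoplus_jM_{je}$.

We use two graded deformation functors:

* $\operatorname{Def}^0_B(C)$ is the set of isomorphism classes of graded deformations of $B$ over $C$;
* $H_B(C)$ is the set of homogeneous ideals $\mathcal J\subset P_C$ lifting $J$ with $P_C/\mathcal J$ flat over $C$.

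Both have hulls. A smooth morphism $F\to G$ of functors with hulls gives $F\sim G$. Smoothness can be tested on *small extensions* $C'\to C$, those with kernel $(\varepsilon)\cong k$ [Sch].

We use three standard facts.

**(F1) Obstructions.** Let $C'\to C$ be a surjection whose kernel $\mathfrak b$ is killed by the maximal ideal. A deformation of $A$ over $C$ has a functorial obstruction to lifting in $T^2(A)\otimes\mathfrak b$, and $T^1(A)\otimes\mathfrak b$ acts transitively on its lifts. If all the data, including $C'\to C$, are graded, then the obstruction has degree zero. Its vanishing gives a graded lift, and $(T^1(A)\otimes\mathfrak b)_0$ acts transitively on graded lifts [LS, P].

**(F2) Base change.** If a $C$-flat coherent sheaf on a proper $C$-scheme has vanishing $H^1$ on the closed fibre, then its $H^0$ is flat and commutes with base change. The same holds for direct images when $R^1$ vanishes on the closed fibre.

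**(F3) Syzygies.** If $t_i(B)\le ie$ for all $i\ge1$, then $B^{(e)}$ satisfies $N_e$, in every characteristic. This is the extension of Green's theorem [G] proved in [BCR, §§4–5].

## 3. The cotangent complex of a Veronese ring

Let $P=k[x_1,\dots,x_N]$ and $V=P^{(e)}$. In Sections 3 and 4, degrees are those of $P$ unless stated otherwise.

**Lemma 3.1.** *Suppose $e\neq0$ in $k$. The map $\rho:\Omega_V\otimes_VP\to\Omega_P$ is surjective in degrees $>e$ and bijective in degrees $>2e$.*

*Proof.* Fix a multidegree $\alpha\in\mathbb N^N$, and let $\epsilon_i$ be the unit vectors. The target has basis $\eta_i=x^\alpha dx_i/x_i$ for $i\in\operatorname{supp}\alpha$. The source is spanned by
$$[\beta]=d(x^\beta)\otimes x^{\alpha-\beta}\qquad(\beta\le\alpha,\ |\beta|=e),$$
and $\rho[\beta]=\sum\beta_i\eta_i$.

Let $|\alpha|>e$. For distinct $i,j\in\operatorname{supp}\alpha$, choose $\gamma\le\alpha-\epsilon_i-\epsilon_j$ with $|\gamma|=e-1$, and put
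$$c_{ij}(\gamma)=[\gamma+\epsilon_i]-[\gamma+\epsilon_j].$$
Its image is $\eta_i-\eta_j$. Modulo these differences, $\rho[\beta]=e\eta_j$. So $\rho$ is surjective.

Now let $|\alpha|>2e$. Differentiating the rolling relation
$$x^{\gamma+\epsilon_i}x^{\gamma'+\epsilon_j}=x^{\gamma+\epsilon_j}x^{\gamma'+\epsilon_i}$$
gives $c_{ij}(\gamma)=c_{ij}(\gamma')$ whenever $\gamma+\gamma'\le\alpha-\epsilon_i-\epsilon_j$.

Suppose two choices $\gamma_1,\gamma_2$ differ by moving one unit between coordinates. Their coordinatewise maximum has size $e$. Since $|\alpha|-2-e\ge e-1$, a single $\gamma'$ works for both. Any two choices are joined by such moves, so $c_{ij}$ is independent of $\gamma$. Choosing a common $\gamma$ for three indices gives $c_{ij}+c_{jl}=c_{il}$.

Any two $\beta$ are also joined by unit moves. Hence the source is spanned by one $[\beta]$ and the $c_{ij}$ with $j$ fixed. Its dimension is at most $|\operatorname{supp}\alpha|$, so $\rho$ is bijective. ∎

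**Lemma 3.2.** *There is $e_0=e_0(N,k)$ such that, for $e\ge e_0$, the module $T_1(V,P)$ vanishes in degrees $\ge4e$.*

*Proof.* We reduce to an affine model by Serre vanishing, in the spirit of Green's use of diagonals [G].

**Step 1: a complex.** Let $W$ be a nonnegatively graded algebra with $W_0=k$, and let $M$ be a graded $W$-module. With tensor products over $k$, put
$$G_1=M\otimes W_+,\qquad G_2=M\otimes W_+^{\otimes2},\qquad G_3=(M\otimes W_+^{\otimes3})\oplus(M\otimes W_+^{\otimes2}).$$
Define $G_2\to G_1$ by
$$u|a|b\mapsto ua|b-u|ab+ub|a.$$
Define $G_3\to G_2$ on the two summands by
$$u|a|b|c\mapsto ua|b|c-u|ab|c+u|a|bc-uc|a|b,\qquad u|a|b\mapsto u|a|b-u|b|a.$$
Call this complex $G(W,M)$.

Its graded dual computes normalized symmetric Hochschild 2-cocycles modulo coboundaries, with values in the graded dual $M^\vee$. These classify commutative square-zero extensions. The resulting group in degree $-s$ is $T^1(W,M^\vee)_{-s}=(T_1(W,M)_s)^*$. Thus $G(W,M)_s$ is exact at $G_2$ if and only if $T_1(W,M)_s=0$.

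**Step 2: the affine model.** Let $O$ be a polynomial ring over $k$, placed in degree zero. Let $\deg z=1$ and $W=k\oplus zO[z]$. We claim that
$$T_1(W,O[z])_3=0.\tag{1}$$

The module $T_2(W,k)$ is a quotient of $\operatorname{Tor}_2^{\operatorname{Sym}W_1}(W,k)$. In degree $q+2$, the latter is the homology of
$$\textstyle\bigwedge^3_kO\otimes W_{q-1}\to\bigwedge^2_kO\otimes W_q\to O\otimes W_{q+1}.$$
For $q\ge2$ this is part of the Koszul complex $\bigwedge^\bullet_kO\otimes O$, which is contracted by wedging with $1\in O$. So $T_2(W,k)$ lives in degrees $\le3$.

The localization $W[z^{-1}]=O[z^{\pm1}]$ is smooth, so $T_1(W,O[z^{\pm1}])=0$. Hence $T_1(W,O[z])$ is a quotient of $T_2(W,O[z^{\pm1}]/O[z])$. The module $O[z^{\pm1}]/O[z]$ has an exhaustive increasing filtration whose factors are sums of copies of $k$ in negative degrees. Its $T_2$ therefore lives in degrees $\le2$. This proves (1).

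**Step 3: globalization.** For the rest of this proof, grade $V$ by $V_j=P_{je}$. For $m\ge0$ put $M^m=\bigoplus_{j\ge0}P_{m+je}$, graded by $j$.

Let $\mathbb P=\operatorname{Proj}P$, whose points are linear functions on $P_1$ up to scalar. Let $\mathbb P'$ be the projective space of cubic forms on $P_1$. For $\mathbf n=(n_0,\dots,n_q)$ with $n_0\ge0$, $n_1,\dots,n_q\ge1$ and $\sum n_i=3$, define
$$\pi_{\mathbf n}:\mathbb P^{\times(q+1)}\to\mathbb P\times\mathbb P',\qquad(w_0,\dots,w_q)\mapsto(w_0,\ w_0^{n_0}\cdots w_q^{n_q}).$$
This map is finite, by unique factorization. The projection formula gives
$$H^0\big((\pi_{\mathbf n*}\mathcal O)(m,e)\big)=P_{m+n_0e}\otimes P_{n_1e}\otimes\cdots\otimes P_{n_qe}.$$
These are exactly the summands of $G(V,M^m)_3$.

Every term of the differentials is a pullback along a partial diagonal or a permutation of factors, and these maps commute with the $\pi_{\mathbf n}$. So there is a complex $\mathcal G_3\to\mathcal G_2\to\mathcal G_1$ of coherent sheaves on $\mathbb P\times\mathbb P'$, *independent of $m$ and $e$*, with
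$$H^0(\mathcal G_\bullet(m,e))=G(V,M^m)_3.$$

For $0\ne x\in P_1$, consider the affine open set $\{(w,\varphi):w(x)\varphi(x)\ne0\}$. These sets cover $\mathbb P\times\mathbb P'$ because $k$ is infinite. The preimage of such a set under $\pi_{\mathbf n}$ is $(\operatorname{Spec}O)^{q+1}$, where $O=P[x^{-1}]_0$. So the sections of $\mathcal G_\bullet$ over it form the complex $G(W,O[z])_3$. By (1), $\mathcal G_\bullet$ is exact at $\mathcal G_2$.

Apply Serre vanishing on $\mathbb P\times\mathbb P'$ to $\ker(\mathcal G_3\to\mathcal G_2)$. We obtain $e_0$ such that
$$T_1(V,M^m)_3=0\quad\text{for all }m,e\ge e_0.$$

Finally, let $e\ge e_0$ and $s\ge4e$, and put $m=s-3e\ge e_0$. The module $\widetilde M=\bigoplus_{j\in\mathbb Z}P_{m+je}$ is a direct summand of $P$, and $T_1(V,\widetilde M)_3$ is the part of $T_1(V,P)$ of original degree $s$. The quotient $\widetilde M/M^m$ has finite length and lives in negative degrees. Since $V$ is defined by quadrics, $T_1(V,k)$ lives in degree 2. Thus $T_1(V,\widetilde M/M^m)_3=0$, and the long exact sequence gives $T_1(V,\widetilde M)_3=0$. ∎

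Since $P$ is smooth, the first three homology modules of $\mathbb L_{P/V}$ are $\operatorname{coker}\rho$, $\ker\rho$ and $T_1(V,P)$. They are finitely generated. So for $e\ge e_0$ invertible in $k$ and $q=0,1,2$,
$$H_q(\mathbb L_{P/V})\text{ has finite length and vanishes in degrees}\ge(q+2)e.\tag{2}$$

## 4. Rolling factors in weights at most zero

**Proposition 4.1.** *Let $e\ge e_0$ be invertible in $k$. Let $B=P/J$ be Gorenstein of dimension $d\le3$, with*
$$\omega_B\cong B((4-d)e),\qquad t_i(B)<ie\quad(i\ge1).\tag{3}$$
*Put $A=B^{(e)}$. Then $T^1(A)_{<0}=0$, and the Veronese map $H_B\to\operatorname{Def}^0_A$ is smooth.*

*Proof.* Write $A=V/I$ with $I=J^{(e)}$.

**Step 1: a vanishing statement.** Put $a=(4-d)e$. Duality gives $B(a)\simeq R\operatorname{Hom}_P(B,\omega_P)[N-d]$, and hence
$$\operatorname{Ext}^i_P(k,B)_j\cong\big(\operatorname{Tor}^P_{i-d}(k,B)_{a-j}\big)^*.$$
By (3), this vanishes unless $i\ge d$ and $a-j\le(i-d)e$. In particular, it vanishes for $j<(4-i)e$. By induction on length, every graded $P$-module $M$ of finite length satisfies
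$$M_{\ge(4-i)e}=0\quad\Longrightarrow\quad\operatorname{Ext}^i_P(M,B)_{\le0}=0.\tag{4}$$

**Step 2: deformations stay in the Veronese cone.** Since $\Omega_P$ is free, the transitivity triangle for $k\to V\to P$ gives
$$T^1(V,B)\cong\operatorname{Ext}^2_P(\mathbb L_{P/V},B).$$
The right side is filtered by subquotients of $\operatorname{Ext}_P^{2-q}(H_q(\mathbb L_{P/V}),B)$ for $q=0,1,2$. By (2) and (4), these vanish in degrees $\le0$. As $A$ is a direct summand of the $V$-module $B$,
$$T^1(V,A)_{\le0}=0.\tag{5}$$

**Step 3: unrolling the equations.** We prove the following claim.

> Let $\nu\le0$, and let $0\to B(\nu)\to E\to J\to0$ be an exact sequence of graded $P$-modules. Every graded $V$-linear section $\sigma:I\to E$ extends to a graded $P$-linear section $J\to E$.

Since $J$ is generated in degrees $<e$, we have surjections
$$J_e\otimes_kP\to I\otimes_VP\to J_{\ge e}.$$
Let $K$ be the kernel of the second map. It is a quotient of the first syzygy module of $J_{\ge e}$. The exact sequence
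$$\operatorname{Tor}^P_2(J/J_{\ge e},k)\to\operatorname{Tor}^P_1(J_{\ge e},k)\to\operatorname{Tor}^P_2(B,k)$$
shows that $K$ is generated in degrees at most $\max(e+1,t_2(B))\le2e$. But $K_{2e}=0$, because $(I\otimes_VP)^{(e)}=I$. Hence $K_{\ge2e}=0$.

The $P$-linear map $I\otimes_VP\to E$ induced by $\sigma$ sends $K$ into $B(\nu)$. By (4) with $i=0$, it kills $K$. It therefore gives a section $\sigma'$ over $J_{\ge e}$.

Now $E/\sigma'(J_{\ge e})$ is an extension of $J/J_{\ge e}$ by $B(\nu)$. It splits by (4) with $i=1$. The kernel of the resulting retraction $E\to B(\nu)$ maps isomorphically to $J$ and contains $\sigma(I)$. This proves the claim.

**Step 4: negative weights.** A homogeneous $V$-linear map $I\to A$ of negative degree $\nu$ is zero unless $\nu\le-e$. By the claim, applied to $E=J\oplus B(\nu)$, it extends to a $P$-linear map $J\to B$ of degree $\nu$. For $\nu\le -e$ this map is zero, since the generators of $J$ have degree $<e$. So $\operatorname{Hom}_V(I,A)_{<0}=0$. The exact sequence
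$$\operatorname{Hom}_V(I,A)\to T^1(A)\to T^1(V,A)$$
and (5) now give $T^1(A)_{<0}=0$.

**Step 5: weight zero.** Let $C'\to C$ be a small extension and $\mathcal J\in H_B(C)$. Let $\mathcal A'$ be a graded flat lift of $\mathcal A=V_C/\mathcal J^{(e)}$. The obstruction to lifting $V_{C'}\to\mathcal A$ to a graded map $V_{C'}\to\mathcal A'$ lies in $T^1(V,A)_0$, which is zero by (5). Any such lift is surjective. Thus $\mathcal A'=V_{C'}/\mathcal I'$ for a lift $\mathcal I'$ of $\mathcal J^{(e)}$.

Let $\widetilde{\mathcal J}\subset P_{C'}$ be the preimage of $\mathcal J$. There is an exact sequence of $P_C$-modules
$$0\to B\xrightarrow{\ \varepsilon\ }\widetilde{\mathcal J}/\varepsilon\widetilde{\mathcal J}\to\mathcal J\to0.$$
By the local criterion of flatness, the lifts of $\mathcal J$ in $H_B(C')$ correspond to graded retractions of the middle term onto $B$.

Since $\mathcal J$ is $C$-flat, tensoring with $k$ gives an exact sequence $0\to B\to E\to J\to0$, and every such retraction factors through $E$. So lifts of $\mathcal J$ correspond to graded $P$-linear splittings of $E\to J$. In the same way, lifts of $\mathcal J^{(e)}$ correspond to graded $V$-linear splittings of $E^{(e)}\to I$.

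By the claim, the splitting given by $\mathcal I'$ extends to $J$. We obtain $\mathcal J'\in H_B(C')$ lifting $\mathcal J$, with $\mathcal J'^{(e)}=\mathcal I'$. ∎

## 5. Positive weights

From now on, $A$ carries its standard grading, with irrelevant ideal $\mathfrak m$.

**Lemma 5.1.** *Let $A$ be standard graded Gorenstein of dimension $d\le2$, with $\omega_A\cong A(4-d)$ and $\operatorname{Proj}A$ smooth. Then $T^2(A)_{>0}=0$.*

*Proof.* By graded local duality, $T^2(A)_\nu$ is dual to $H^{d-2}_{\mathfrak m}(\mathbb L_{A/k})_{4-d-\nu}$. For $q>0$ the module $T_q(A,A)$ has finite length, since $A$ is smooth away from $\mathfrak m$. The hypercohomology spectral sequence therefore gives
$$H^{d-2}_{\mathfrak m}(\mathbb L_{A/k})=H^0_{\mathfrak m}\big(T_{2-d}(A,A)\big).$$
We must show that this vanishes in degrees $\le3-d$. Write $A=\Sigma/\mathfrak i$ with $\Sigma=\operatorname{Sym}A_1$, so that $\mathfrak i$ starts in degree at least 2.

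*Case $d=2$.* An element of $\Omega_A$ of degree $\le1$ has the form $du$ with $u\in A_1$. The Euler derivation $\Omega_A\to A$ sends it to $u$. If $du$ is $\mathfrak m$-torsion, then so is $u$, and hence $u=0$.

*Case $d=1$.* We have $T_1(A,A)=\ker(\mathfrak i/\mathfrak i^2\to\Omega_\Sigma\otimes A)$. An element of degree $\le2$ is a quadric $f\in\mathfrak i$ whose partial derivatives all vanish. So either $f=0$, or $\operatorname{char}k=2$ and $f$ is the square of a linear form over $\bar k$. The ring $A\otimes\bar k$ is Cohen–Macaulay and generically reduced, hence reduced. Since $\mathfrak i$ contains no linear form, $f=0$ in both cases.

*Case $d=0$.* Choose a minimal graded free cover $F\to\mathfrak i$, with kernel $U$. Let $U_0\subset U$ be the submodule of Koszul relations. Then $T_2(A,A)=\ker(U/U_0\to F/\mathfrak iF)$. This vanishes in degrees $\le3$, because $\mathfrak iF$ does. ∎

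The next lemma is implicit in the theory of equivariant versal deformations [P]. We give a proof that also covers mixed characteristic.

**Lemma 5.2.** *Let $A$ be standard graded, with $\dim_kT^1(A)<\infty$, $T^1(A)_{<0}=0$ and $T^2(A)_{>0}=0$. Then $\operatorname{Def}_A\sim\operatorname{Def}_A^0$.*

*Proof.* Let $D_0$ be a hull of $\operatorname{Def}^0_A$. Choose a homogeneous basis $\xi_1,\dots,\xi_s$ of $T^1(A)_{>0}$. Put $D=D_0[[v_1,\dots,v_s]]$, with maximal ideal $\mathfrak n$. Grade each $D/\mathfrak n^j$ by placing $D_0$ in degree zero and setting $\deg v_i=-\deg\xi_i<0$.

We first construct compatible graded deformations over the rings $D/\mathfrak n^j$ that restrict, at $v=0$, to the versal graded deformation. Suppose this has been done for $j$, and put $\mathfrak b=\mathfrak n^j/\mathfrak n^{j+1}$. Both $T^2(A)$ and $\mathfrak b$ live in degrees $\le0$. By (F1), the obstruction lies in $T^2(A)_0\otimes\mathfrak b_0$. It is therefore unchanged by setting $v=0$, and so it vanishes.

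Choose a graded lift, and correct it by an element of $T^1(A)_0\otimes\mathfrak b_0$ so that it has the prescribed restriction at $v=0$. For $j=1$, also arrange that the direction $v_i$ has Kodaira–Spencer class $\xi_i$. We obtain a morphism $\operatorname{Hom}_\Lambda(D,-)\to\operatorname{Def}_A$ that is bijective on tangent spaces. It remains to show that this morphism is smooth.

Write $D_0=\Gamma_0/\mathfrak j_0$, where $\Gamma_0$ is a power series ring over $\Lambda$ in the minimal number of variables. Put $\Gamma=\Gamma_0[[v]]$ and $\mathfrak j=\mathfrak j_0\Gamma$. Setting $v=0$ identifies
$$\mathfrak o:=\mathfrak j/\mathfrak m_\Gamma\mathfrak j\ \cong\ \mathfrak j_0/\mathfrak m_{\Gamma_0}\mathfrak j_0.$$
By Artin–Rees, we may work modulo high powers of the maximal ideals without changing $\mathfrak o$. Let $\theta\in T^2(A)\otimes\mathfrak o$ be the obstruction to extending our family to $\Gamma/\mathfrak m_\Gamma\mathfrak j$. By functoriality, it is also the obstruction to extending the versal graded family to $\Gamma_0/\mathfrak m_{\Gamma_0}\mathfrak j_0$.

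For every nonzero linear map $\lambda:\mathfrak o\to k$, we have $(1\otimes\lambda)\theta\ne0$. Otherwise the versal graded family would extend to the small extension of $D_0$ defined by $\lambda$. That extension would then split, by versality, contradicting the minimality of $\Gamma_0$.

Now let $C'\to C$ be small and let $\phi:D\to C$ be given. Suppose the induced deformation over $C$ has a lift $\mathcal A'$. Lift $\phi$ to a map $\Gamma\to C'$. Its restriction to $\mathfrak j$ defines $\lambda:\mathfrak o\to k$, and $(1\otimes\lambda)\theta=0$ because $\mathcal A'$ exists. Hence $\lambda=0$, so $\phi$ lifts to $D\to C'$. Since the tangent map is surjective, we can adjust this lift so that it induces $\mathcal A'$. ∎

## 6. Constructing the ring $B$

**Lemma 6.1.** *Let $J_1\subset J_2\subset P$ be homogeneous ideals that agree in degrees $\le\tau$, where $\tau\ge t_1(P/J_1),\,t_2(P/J_1)$. Then every $\mathcal J_2\in H_{P/J_2}(C)$ contains a unique $\mathcal J_1\in H_{P/J_1}(C)$. This defines a morphism $H_{P/J_2}\to H_{P/J_1}$.*

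*Proof.* Lift minimal generators $g_i$ of $J_1$ to homogeneous elements of $\mathcal J_2$, and let $\mathcal J_1$ be the ideal they generate. For $j\le\tau$, the map $\bigoplus_i(P_C)_{j-\deg g_i}\to(\mathcal J_2)_j$ is a surjection of free $C$-modules. So the relations of degree $\le\tau$ among the $g_i$ lift. These generate all relations, so $P_C/\mathcal J_1$ is flat.

By Nakayama's lemma, any other choice agrees with $\mathcal J_2$ in degrees $\le\tau$ and is generated in those degrees. This gives uniqueness. ∎

**Proposition 6.2.** *Let $Y$ and $d$ be as in Theorem 2. There is a polynomial ring $P$ with the following property. For every sufficiently large $e$, it has a graded Gorenstein quotient $B$ of dimension $d$ that satisfies (3), has $\operatorname{Proj}B$ smooth, and has $H_B\sim\operatorname{Hilb}_Y$.*

*Proof.* Throughout, $C'\to C$ is a small extension.

**Step 1: a rational variety.** We use Mumford's blow-up construction [M]; see also [LiS]. Let $\pi:Z_1\to\mathbb P^r$ be the blow-up of $Y$, with exceptional divisor $X$. Then
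$$R\pi_*\mathcal O=R\pi_*\mathcal O(X)=\mathcal O,\qquad R\pi_*\mathcal O(-X)=\mathcal I_Y.$$
We show that blowing up gives a smooth morphism $\operatorname{Hilb}_Y\to\operatorname{Def}_{Z_1}$.

Let $\mathcal Z'$ be a lift of $\operatorname{Bl}_{\mathcal Y}\mathbb P^r_C$ to $C'$. Line bundles lift, because $H^2(\mathcal O_{Z_1})=0$. Sections of the deformations of $\pi^*\mathcal O(1)$ and $\mathcal O(X)$ lift by (F2). We obtain a morphism $\pi':\mathcal Z'\to\mathbb P^r_{C'}$ and a relative Cartier divisor $\mathcal X'$ lifting the given ones.

By (F2), $\pi'_*\mathcal O=\mathcal O$, and $\pi'_*\mathcal O(-\mathcal X')$ is the ideal of a flat lift $\mathcal Y'$ of $\mathcal Y$. By Nakayama's lemma, this ideal generates $\mathcal O(-\mathcal X')$. So $\pi'$ factors through a map $\mathcal Z'\to\operatorname{Bl}_{\mathcal Y'}\mathbb P^r_{C'}$. This is a map of flat schemes and an isomorphism over $C$, hence an isomorphism. Smoothness follows.

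Put $Z=Z_1\times\mathbb P^8$ and $n=\dim Z\ge8$. By the Künneth formula, $H^i(\mathcal O_Z)=0$ for $i>0$, and $H^i(T_{Z_1})\to H^i(T_Z)$ is bijective for $i=1,2$. So $\operatorname{Def}_{Z_1}\to\operatorname{Def}_Z$ is smooth, and $\operatorname{Def}_Z\sim\operatorname{Hilb}_Y$.

**Step 2: a Cohen–Macaulay ring.** Let $L$ be a sufficiently high power of an ample line bundle on $Z$. Then $R=\bigoplus_jH^0(L^j)$ is generated in degree one, and
$$H^i(L^j)=0\qquad(0<i<n,\ j\in\mathbb Z).\tag{6}$$
So $R$ is Cohen–Macaulay of dimension $n+1$. Fix $P=\operatorname{Sym}R_1$.

The morphism $H_R\to\operatorname{Def}_Z$ given by Proj is smooth. Indeed, by (6) and (F2), any graded deformation of $R$ is the section ring of its polarized Proj $(\mathcal Z,\mathcal L)$. The bundle $\mathcal L$ extends to any lift of $\mathcal Z$, because $H^2(\mathcal O_Z)=0$. The section ring of the extension is a flat lift, and the given generators of degree one lift to it.

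**Step 3: a Gorenstein ring.** For $b\gg0$, choose a smooth divisor $\Delta\in|L^b\otimes\omega_Z^{-1}|$ with $H^1(\mathcal O_Z(\Delta))=0$. Its ideal in $R$ is
$$\mathfrak a=\bigoplus_jH^0(L^j(-\Delta))\cong\omega_R(-b).$$
Hence $Q=R/\mathfrak a$ is Cohen–Macaulay of dimension $n$. Applying $\operatorname{Hom}_R(-,\omega_R)$ to $0\to\mathfrak a\to R\to Q\to0$ gives $\omega_Q\cong Q(b)$. So $Q$ is Gorenstein.

For $b\gg0$, Lemma 6.1 gives a morphism $H_Q\to H_R$. We show that it is smooth.

By Serre duality and (6), $H^1(L^j(-\Delta))=0$ for all $j$. Let $\mathcal R$ be a graded deformation of $R$, with Proj $(\mathcal Z,\mathcal L)$. For a relative Cartier divisor $\mathcal D\subset\mathcal Z$ lifting $\Delta$, (F2) shows that $\bigoplus_jH^0(\mathcal L^j(-\mathcal D))$ defines a flat quotient of $\mathcal R$ lifting $Q$, compatibly with base change. Every graded flat quotient lifting $Q$ arises in this way, from its own Proj: its ideal is contained in the ideal just described, and the two are equal by Nakayama's lemma.

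Finally, $\mathcal D$ extends to every lift of $\mathcal Z$, because $H^2(\mathcal O_Z)=H^1(\mathcal O_Z(\Delta))=0$. So $H_Q\to H_R$ is smooth.

**Step 4: a complete intersection in $Q$.** The rings $P$ and $Q$ are now fixed. Put $\tau=\max_it_i(Q)$ and $c=n-d\ge5$. Given $e$, choose integers $\delta_1,\dots,\delta_c$, differing from each other by at most one, with
$$b+\sum_j\delta_j=(4-d)e.$$
Since $0<(4-d)/c\le4/5$, we have $\tau<\delta_j<e-\tau$ for all sufficiently large $e$.

Choose general $f_j\in Q_{\delta_j}$, and put $B=Q/(f_1,\dots,f_c)$. The $f_j$ form a regular sequence, and $\operatorname{Proj}B$ is smooth by Bertini's theorem (it is empty if $d=0$). The ring $B$ is Gorenstein of dimension $d$, with $\omega_B\cong B((4-d)e)$.

The minimal resolution of $Q$, tensored with the Koszul complex on lifts of the $f_j$ to $P$, resolves $B$. So for $i\ge1$,
$$t_i(B)\le\tau+i\max_j\delta_j<ie.$$
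Thus (3) holds.

Lemma 6.1 gives a morphism $H_B\to H_Q$. In any graded deformation of $Q$, the graded flat quotients lifting $B$ are exactly the quotients by homogeneous lifts of the regular sequence $f_1,\dots,f_c$. Such lifts extend along $C'\to C$, so the morphism is smooth. Altogether,
$$H_B\sim H_Q\sim H_R\sim\operatorname{Def}_Z\sim\operatorname{Hilb}_Y.\qquad∎$$

## 7. Proofs of the theorems

**Proof of Theorem 2.** Take $P$ from Proposition 6.2. It does not depend on $e$. So we may choose $e\ge\max(e_0,p)$, invertible in $k$ and large enough for that proposition. Let $B$ be the resulting ring, and put $A=B^{(e)}$ with its standard grading.

Local cohomology commutes with taking Veronese parts. Hence $A$ is Cohen–Macaulay, with $\omega_A\cong\omega_B^{(e)}\cong A(4-d)$. The scheme $\operatorname{Proj}A=\operatorname{Proj}B$ is smooth, and $A$ satisfies $N_p$ by (F3). Propositions 4.1 and 6.2 give
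$$T^1(A)_{<0}=0,\qquad\operatorname{Def}^0_A\sim\operatorname{Hilb}_Y.$$

Let $d\le2$. The space $T^1(A)$ is finite-dimensional, because the singularity is isolated. Lemmas 5.1 and 5.2 then give $\operatorname{Def}_A\sim\operatorname{Hilb}_Y$.

Let $d=3$, and put $S=\operatorname{Proj}A$. Since $A$ has depth three, $A_j=H^0(\mathcal O_S(j))$ and $H^1(\mathcal O_S(j))=0$ for all $j$. Also $\omega_S\cong\mathcal O_S(1)$, so $A$ is the canonical ring of $S$.

Let $\mathcal A$ be a graded deformation of $A$, with Proj $\mathcal S$. Since $H^1(\mathcal O_S)=0$, we have $\mathcal O_{\mathcal S}(1)\cong\omega_{\mathcal S/C}$. By (F2), $\mathcal A$ is the relative canonical ring of $\mathcal S$, and the relative canonical ring of any lift of $\mathcal S$ is a flat lift of $\mathcal A$. So $\operatorname{Def}^0_A\to\operatorname{Def}_S$ is smooth, and $\operatorname{Def}_S\sim\operatorname{Hilb}_Y$. ∎

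**Proof of Theorem 1.** Fix a singularity type. By [V, Theorem 1.1], it occurs at a point $y$ of $\mathcal H=\operatorname{Hilb}(\mathbb P^5_{\mathbb Z})$ that represents a smooth surface.

Let $k=\kappa(y)(u)$, with $u$ an indeterminate. This field is infinite, and it is finitely and separably generated over its prime field. So it is the residue field of a point $\eta$ on a smooth ℤ-scheme $U$. Put $\Lambda=\widehat{\mathcal O}_{U,\eta}$, and let $Y\subset\mathbb P^5_k$ be the surface given by $y$. The functor $\operatorname{Hilb}_Y$ is prorepresented by the complete local ring of $\mathcal H\times U$ at the $k$-point $(y,\eta)$. This pointed scheme has the given type.

Apply Theorem 2. For $d=2$, the ring $A$ is normal by Serre's criterion, and $\operatorname{Proj}A$ is a smooth curve with canonical bundle $\mathcal O(2)$. This proves (1). For $d=1$, the ring $A$ is geometrically reduced, which proves (2). The case $d=3$ proves (4).

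For $d=0$, the ring $A$ is Artinian Gorenstein of socle degree four. Embed $\operatorname{Spec}A$ in $\mathbb A^m_k$, and let $s=\dim_kA$. The local Hilbert functor of this subscheme is smooth over $\operatorname{Def}_A$, because algebra generators lift. So, after multiplying by affine spaces, $\operatorname{Hilb}^s(\mathbb A^m_{\mathbb Z})\times U$ and $\mathcal H\times U$ have isomorphic complete local rings at the corresponding points.

By Artin approximation [Ar, Corollary 2.6], two pointed schemes of finite type over ℤ with isomorphic complete local rings have a common étale neighbourhood. Hence $\operatorname{Hilb}^s(\mathbb A^m_{\mathbb Z})$ has the given singularity type at the Gorenstein point $[A]$. This proves (3). ∎
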